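\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}

\title{Optimal Mechanism Design Takes Exponential Time,\\ Even for Small Values Set by Fair Coins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Daskalakis, Deckelbaum and Tzamos proved that revenue-optimal mechanism design is {\tt \#P}-hard for one additive bidder with independent two-point values. We determine the complexity of their problem. It is {\tt EXP}-complete, and its deterministic time complexity for $n$ items is unconditionally $2^{\Theta(n)}$. This holds even if a fair coin chooses each value from two integers of magnitude $\poly(n)$. On these instances an expected polynomial-time solution exists if and only if ${\tt ZPP}={\tt EXP}$, and approximating the optimal revenue within $1-1/\poly(n)$ is {\tt PSPACE}-hard.

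The reason is that optimal mechanisms are universal computers. For every language decidable in time $2^{O(N)}$, there is an instance with $O(N)$ items in which every optimal mechanism decides the language on a constant fraction of the bidder's types. So hardness persists after unlimited preprocessing of the prior. In the proof, a constant number of items creates a polytope of tied optimal mechanisms, and breaking the tie for the remaining items amounts to running a machine.
\end{abstract}

\section{Introduction}

A seller has $n$ items and faces one additive, quasi-linear bidder. Each item has two possible values, and the values are independent. For a single item the optimal mechanism is a posted price~\cite{Mye}. For many items it is the solution of a linear program with $2^{O(n)}$ variables and constraints. Can the seller do substantially better than solving this program?

Daskalakis, Deckelbaum and Tzamos~\cite{DDT} showed that no expected polynomial-time solution exists unless ${\tt ZPP}\supseteq{\tt P}^{\#{\tt P}}$. Their instances use exponentially large values and a finely tuned probability. The optimal mechanism for these instances is determined by one threshold, which is hard to find but easy to use. Their theorem therefore leaves room for a polynomial-space algorithm, a pseudo-polynomial algorithm, an efficient mechanism that is merely hard to discover, or a fully polynomial-time approximation scheme (FPTAS). We rule out all four under standard assumptions.

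Call an instance a \emph{coin instance} if each item takes two positive integer values with probability $1/2$ each. Call it \emph{$c$-small} if all values are at most $n^c$. The computational problems are defined in Section~\ref{sec:omd}.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that the following hold for $c$-small coin instances.
\begin{enumerate}
\item[(a)] The allocation problem and the revenue problem are {\tt EXP}-complete. Both are solvable in time $2^{O(n)}$, and every deterministic algorithm for either takes time $2^{\Omega(n)}$ for infinitely many $n$.
\item[(b)] Optimal mechanism design has an expected polynomial-time solution if and only if ${\tt ZPP}={\tt EXP}$. It has no solution even with free preprocessing, unless ${\tt EXP}\subseteq{\tt P/poly}$.
\end{enumerate}
\end{theorem}

The lower bound in (a) needs no hypothesis. The hypothesis in the first sentence of (b) cannot be weakened, since it is also necessary. The hardness of allocation comes from the following statement about what optimal mechanisms can express.

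\begin{theorem}\label{thm:univ}
For every language $A\in{\tt DTIME}(2^{O(N)})$ there is a constant $c$ with the following property. Given $N$, one can construct in time $\poly(N)$ a $c$-small coin instance with $O(N)$ items, a list of $N$ input items, an output item $o$, and prescribed values for at most $c$ items that are not input items. In every optimal mechanism, a type with the prescribed values receives $o$ with probability $1$ if the coins of the input items spell a word of $A$, and with probability $0$ otherwise.
\end{theorem}

The construction is stable enough to answer the FPTAS question that closes~\cite{DDT}.

\begin{theorem}\label{thm:approx}
There is a constant $c$ such that, for $c$-small coin instances, approximating the optimal revenue within a factor $1-n^{-c}$ is {\tt PSPACE}-hard. There is no expected polynomial-time $(1-n^{-c})$-optimal solution unless ${\tt BPP}={\tt PSPACE}$, and none with free preprocessing unless ${\tt PSPACE}\subseteq{\tt P/poly}$.
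\end{theorem}

\subsection{The Optimal Mechanism Design Problem}\label{sec:omd}

We use the model of~\cite{DDT}. The input lists the two values of each item and their probabilities. A mechanism may have any format and may be randomized. The bidder may stay out, plays a best response, and breaks ties in favor of a higher expected payment. We write $\OPT$ for the largest expected revenue.

A \emph{solution} is a pair $(\mathcal C,\mathcal S)$ of expected polynomial-time algorithms. Given an instance, $\mathcal C$ outputs an encoding of an optimal mechanism. Given the instance, the encoding and a type, $\mathcal S$ samples the allocation and price that this type obtains. With \emph{free preprocessing}, $\mathcal C$ may be any function whose output has polynomial length. An \emph{$\alpha$-optimal} solution need only earn $\alpha\cdot\OPT$.

In the \emph{allocation problem} we are given an instance, an item and a type. We are promised that the type gets the item with probability $0$ in all optimal mechanisms or with probability $1$ in all of them, and must decide which. The \emph{revenue problem} asks whether $\OPT\ge R$ for a given rational $R$; running times suppress a factor polynomial in the length of $R$.

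\subsection{Techniques}

A product of fair coins gives a reduction very little control. There are $2^n$ equally likely types and only $2n$ numbers to choose. We use three kinds of items.

\begin{itemize}
\item A constant number of \emph{heavy} items form an instance like those of~\cite{DDT}, in which a discounted grand bundle is optimal. We arrange ties, so that the bidder's utility can move in prescribed intervals at no cost.
\item A constant number of \emph{light} items index these intervals by the nodes of a lattice. Incentive constraints make the utility supermodular on the lattice, and we use selected squares of the lattice to impose a given linear system.
\item All remaining items are \emph{address} items. Their low values are relatively so small that they only break ties. For every outcome $x$ of their coins, the seller must choose a solution of the linear system. Incentive constraints force this choice to be monotone in $x$.
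\end{itemize}

Pointwise linear constraints let a machine change its state, and monotonicity lets it flip bits of $x$. Small perturbations of the objective give it access to weighted sums of these bits. This suffices to simulate alternating machines and interactive proofs whose memory is $x$. Since each address item supplies one bit of memory, the resulting time bound is tight.

\subsection{Related Work}

The closest work is~\cite{DDT}. We borrow its linear program, the argument behind Lemma~\ref{lem:up}, the regrouping of revenue by utilities, and the discounted-bundle utility. Later exact lower bounds are also at the level of {\tt \#P}. Chen et al.~\cite{CDOPSY} treat a unit-demand bidder with three-point values. Chen, Matikas, Paparas and Yannakakis~\cite{CMPY} treat deterministic mechanisms for two-point values, and also solve the i.i.d.\ two-point case in polynomial time. Liu, Liu and Wang~\cite{LLW} prove {\tt \#P}-hardness for i.i.d.\ items with growing support. Like us, they perturb a tie and use a stability estimate to control all optimal mechanisms. In the hard single-bidder instances of~\cite{CMPY,LLW}, the optimum is one of two simple mechanisms.

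For approximation, Babaioff et al.~\cite{BILW} give a constant factor, and Kothari et al.~\cite{KMSSW} give a quasi-polynomial scheme for constant support size. Lin, Shi and Xie~\cite{LSX} recently obtained an efficient polynomial-time approximation scheme. Theorem~\ref{thm:approx} shows that its dependence on the accuracy cannot be made polynomial unless ${\tt P}={\tt PSPACE}$. Exponential menus were known to be necessary at loss $1/n$~\cite{BGN}, but that bound already holds for selling separately and does not imply computational hardness.

Our other ingredients are classical. They are linear inequalities for gates and games~\cite{DLR,Con}, register machines~\cite{Min}, alternation~\cite{CKS}, and the interactive proof for {\tt PSPACE}~\cite{LFKN,Sha} in Shen's form~\cite{Shen}. Systems of square inequalities on a lattice also arise in the submodular extension problem~\cite{SV,BK}.

\subsection{Further Results and Discussion}

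Section~\ref{sec:beyond} gives three more consequences. With $t$ distinct item distributions, the time $n^{O(t)}$ obtained from symmetry is optimal. Optimal allocation probabilities can have exponentially many digits. Finally, the seller cannot delegate the computation to a powerful bidder, as is possible for the instances of~\cite{DDT}, unless ${\tt PSPACE}={\tt EXP}$.

\section{Preliminaries}

Item $i$ has low value $a_i>0$ and high value $a_i+d_i$, where $d_i>0$ is its \emph{gap}. A type is a point $\theta\in\{0,1\}^n$, with $\theta_i=1$ meaning high. By the revelation principle it suffices to study direct, incentive compatible, individually rational mechanisms. We write $q_i(\theta)$ for the allocation probabilities, $u(\theta)$ for the utility, and $g_i=d_iq_i$.

Unless a random process is specified, expectations are over uniform points of a cube. For a function $f$ on a cube, $\partial_jf(x)$ is its value with $x_j$ set to $1$ minus its value with $x_j$ set to $0$. We often use $\E|\partial_jf|\le2\E|f|$. Call $f$ \emph{admissible} if $0\le\partial_jf\le d_j$ everywhere, for every coordinate $j$. Put $z_+=\max(z,0)$ and $z_-=(-z)_+$.

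\begin{definition}
A \emph{subset-sum machine} has a number $k$ of groups and finitely many states of the forms below. Two states, possibly equal, are named $\yes$ and $\no$. A \emph{layout} consists of disjoint sets of bits $G_1,\dots,G_k$ with union $G$, a positive integer size $d_j$ for each bit, and an integer constant for each test. A configuration is a state together with a point $x\in\{0,1\}^G$. Put $s_i(x)=\sum_{j\in G_i}d_jx_j$.
\end{definition}

\begin{center}\small
\begin{tabular}{lll}
state $r$ & behavior & inequalities\\ \hline
accept & accept & $V_r\ge1$\\
reject & reject & none\\
or$(r',r'')$ & the player picks $r'$ or $r''$ & $V_r\ge V_{r'}$, \ $V_r\ge V_{r''}$\\
and$(r',r'')$ & both must accept & $V_r\ge V_{r'}+V_{r''}-1$\\
coin$(r',r'')$ & a fair coin picks $r'$ or $r''$ & $V_r\ge(V_{r'}+V_{r''})/2$\\
test$(r')$ & go to $r'$ if $\ell_r\le0$, else reject & $V_r\ge V_{r'}-(\ell_r)_+$\\
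up$(i,r')$ & go to $r'$, or raise a bit of $G_i$ and stay & $V_r\ge V_{r'}$, \ $\partial_jV_r\le0$ for $j\in G_i$\\
down$(i,r')$ & go to $r'$, or lower a bit of $G_i$ and stay & $V_r\ge V_{r'}$, \ $\partial_jV_r\ge0$ for $j\in G_i$
\end{tabular}
\end{center}

The player makes the choices at up and down states. The expression $\ell_r$ is an integer combination of $s_1,\dots,s_k$, fixed by the machine, plus the constant given by the layout.

A \emph{certificate} is a family of functions $V_r,\pi$ on $\{0,1\}^G$ that satisfies the inequalities of the table, together with
\[
0\le V_r\le1,\qquad V_{\yes}\le\pi\le1-V_{\no}.
\]
For an arbitrary real family, $\viol(x)$ is the sum of the amounts by which these inequalities fail at $x$. Its \emph{defect} is $\E\,\viol$.

Let $G_{\le i}=G_1\cup\dots\cup G_i$, let $\bar s_i=s_1+\dots+s_i$, and let $T_i$ be the total size of $G_{\le i}$. For an integer $P\ge2$, a layout is \emph{$P$-bounded} if $T_k$ and the absolute values of the test constants are at most $P$, and $\Pr[\bar s_i=T_i/2]\ge1/P$ for every $i$.

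\subsection{Proof Plan}

Sections~\ref{sec:lp} and~\ref{sec:char} prove the following reduction. Section~\ref{sec:hard} applies it to suitable machines.

\begin{proposition}\label{prop}
Fix a subset-sum machine. There is a constant $C$ such that, from any $P$-bounded layout, one can compute in time $P^{O(1)}$ a coin instance and a rational $R^*\le P^C$ as follows. The items are the bits of $G$, an item $o$, and at most $C$ others. All values are at most $P^C$, and bits of the same group and size give identically distributed items. There is a fixed setting of the coins outside $G$ such that, writing $\theta_x$ for the type that combines it with $x\in\{0,1\}^G$:
\begin{enumerate}
\item[(i)] $\OPT\le R^*$, with equality if a certificate exists.
\item[(ii)] If a mechanism earns $R^*-\varepsilon$, then $\pi(x)=q_o(\theta_x)$ belongs to a family of defect at most $P^C\varepsilon$.
\end{enumerate}
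\end{proposition}

In Sections~\ref{sec:lp} and~\ref{sec:char}, constants and $O(\cdot)$ depend only on the machine. We allow rational values and clear denominators at the end.

\section{A Linear Programming Approach}\label{sec:lp}

\subsection{The Revenue Program}

The constraints on a mechanism are $u\ge0$, $0\le g_i\le d_i$, and
\begin{equation}\label{eq:ic}
u(\theta')\ge u(\theta)+\sum_i(\theta'_i-\theta_i)\,g_i(\theta)\qquad\text{for all }\theta,\theta'.
\end{equation}
They imply that $u$ is admissible and that $g_i(\theta)\le\partial_iu(\theta)$ when $\theta_i=0$. We specify low values through \emph{weights} $w_i>0$ and a constant $\kappa>0$, by $a_i=w_id_i/(2\kappa)$. With fair coins, the revenue $\E[\sum_i(a_i+d_i\theta_i)q_i-u]$ is then at most
\begin{equation}\label{eq:rev}
\frac12\sum_i(a_i+d_i)+\frac1\kappa\,\E\Big[\frac12\sum_{i:\theta_i=0}w_ig_i(\theta)-\kappa u(\theta)\Big].
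\end{equation}
Equality holds if high items are always allocated.

\begin{lemma}\label{lem:up}
Let $u\ge0$ be admissible, and let $g_i(\theta)\ge0$ be given whenever $\theta_i=0$. Suppose that \eqref{eq:ic} holds for all $\theta'\ge\theta$. Then setting $g_i(\theta)=d_i$ for $\theta_i=1$ gives a mechanism.
\end{lemma}
\begin{proof}
For $\theta_i=0$ we have $g_i\le\partial_iu\le d_i$. For general $\theta'$, admissibility gives $u(\theta')\ge u(\theta\vee\theta')-\sum_{i:\theta_i>\theta'_i}d_i$. Now apply the hypothesis to $\theta\vee\theta'$.
\end{proof}

\subsection{A Linear System of Constant Size}\label{sec:system}

Add to $G$ a coordinate $o$ with $d_o=1/2$. Our \emph{unknowns} are functions on $\{0,1\}^{G\cup\{o\}}$. Here they are, with their \emph{intended} values for a certificate $(V,\pi)$:
\[
H_i=\bar s_i,\quad U_i=|\bar s_i-T_i/2|,\quad X_r=(\ell_r)_+\ \ (r\text{ a test}),\quad V_r,\quad Z=x_o,\quad W=x_o\pi.
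\]
Put $H_0=0$ and $H=H_k$. We impose the following constraints pointwise.
\begin{enumerate}
\item $U_i\ge\pm(H_i-T_i/2)$.
\item $X_r\ge0$, and $X_r$ is at least $\ell_r$ with each $s_i$ replaced by $H_i-H_{i-1}$.
\item $0\le V_r\le1$, and the inequalities of the table that contain no $\partial_j$, with $X_r$ in place of $(\ell_r)_+$.
\item $0\le W\le Z\le1$ and $V_{\yes}+Z-1\le W\le1-V_{\no}$.
\end{enumerate}

Only admissible functions can be stored as utilities, so we change variables. Let $K\ge1$ be an integer bounding the absolute values of the coefficients of the $s_i$ in tests. The \emph{primary symbols} are
\[
H_i,\qquad \frac Z2,\qquad\frac{H+W}2,\qquad\frac{H+U_i}2,\qquad\frac{H+V_r}2,\qquad\frac{H+X_r/K}2 .
\]
Each unknown is a fixed linear combination of these. We add further symbols, tied to the primary ones by linear equations. One is $H+Z/2$. For each up or down state $r$ acting on $G_i$ we also add
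\begin{equation}\label{eq:mono}
\frac{H-(H_i-H_{i-1})\mp V_r}2\qquad(-\text{ for up},\ +\text{ for down}).
\end{equation}
The intended values satisfy all constraints, and they make all symbols admissible. Indeed, for $j\in G$ we have $\partial_jH=d_j\ge1$, while $W$, $U_i$, $V_r$ and $X_r/K$ have $j$-differences at most $d_j$ in absolute value. In direction $o$ every symbol has difference in $[0,1/2]$. Admissibility of \eqref{eq:mono} along $G_i$ follows from the sign condition on $\partial_jV_r$.

Next we reduce to \emph{elementary} constraints, which are equations $h=h'+h''$ and comparisons $h'\le h+c$. Write each linear inequality as $\sum n_hh\le\sum n'_hh+c$ with nonnegative integer coefficients, and choose $p$ so that $2^p$ is at least both coefficient sums. Introduce a symbol $0$ by the equation $0=0+0$, and the symbols $h/2,\dots,h/2^p$ by equations such as $h=h/2+h/2$. Then introduce the partial sums of both sides of the inequality divided by $2^p$, and compare the two totals.

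Each new symbol is a nonnegative combination of old ones with total coefficient at most $1$, so its intended value is admissible. If the elementary constraints fail by at most $\varepsilon$ at a point, the original ones fail there by $O(\varepsilon)$. Fix an integer $B=O(P)$ that bounds the absolute values of all intended symbols and all constants $c$. Only these constants depend on the layout.

\subsection{Placing the System on a Lattice}\label{sec:lattice}

We now build a set $\mathcal L$ of $L=O(1)$ \emph{light items}. Its subsets are called \emph{nodes}. A \emph{square} $(S;e,e')$, for distinct $e,e'\notin S$, has bottom $S$, sides $S+e$ and $S+e'$, and top $S+e+e'$. The \emph{second difference} of a function on a square is its sum over top and bottom minus its sum over the sides. Some nodes will be \emph{live} and labeled with a symbol, and some squares will be \emph{marked}. A \emph{fresh} item is a new element of $\mathcal L$.

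\paragraph{Homes.} Start with items $z_1,\dots,z_k,\alpha,\beta$. Each symbol labels a live node, its \emph{home}. The home of $H_i$ is $\{z_i\}$, that of $Z/2$ is $\{\alpha\}$, and that of $(H+W)/2$ is $S^*=\{\alpha,\beta\}$. Every other home consists of two fresh items. The nodes $\emptyset$ and $\{\beta\}$ are also live, with label $H+Z/2$, but are not homes. Call $\emptyset,\{z_i\},\{\alpha\},\{\beta\},S^*$ the \emph{exposed} nodes.

\paragraph{Constraints.} For each elementary constraint, take a set $A$ of two fresh items and two more fresh items $e,e'$, and mark $(A;e,e')$. For an equation $h=h'+h''$, make $A,A+e,A+e'$ live with labels $h,h',h''$. For a comparison $h'\le h+c$, make $A,A+e$ live with labels $h,h'$, and give the top the offset $c(A+e+e')=c$. All other nodes have offset $0$. Call the live nodes of this step \emph{ports}.

\paragraph{Wires.} Join each port $A$ to the home $A'$ of its label, using two fresh items $y,y'$, by the path
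\[
A,\quad A+y,\quad A+y+y',\quad\dots,\quad\{y,y'\},\quad\dots,\quad A'+y+y',\quad A'+y',\quad A'.
\]
The path deletes the elements of $A$ one at a time, and then inserts those of $A'$. All its nodes are live and have the same label. For each edge $\{S,S+e\}$ of the path, take a fresh $e'$ and mark $(S;e,e')$.

\medskip
No other node is live. Marked squares that do not come from comparisons are called \emph{equalities}. Given numbers $f_S$ at the nodes, the \emph{slack} $\sigma$ of a marked square is the second difference of $f$ plus the offset of the top.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item[(a)] Let $f_S$ be the intended value of the label at live nodes, and $0$ elsewhere. Then all slacks are nonnegative, and those of equalities vanish. Conversely, suppose that $|f_S|\le\varepsilon$ at non-live nodes, all slacks are at least $-\varepsilon$, and those of equalities are at most $\varepsilon$. Then the values at the homes satisfy the elementary constraints up to $O(\varepsilon)$.
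\item[(b)] Every live node $S$ that is not exposed has an element $e$ such that $S-e$ is not live.
\item[(c)] No marked top contains another. There is an integer function $F$ on nodes whose second difference is $0$ on marked squares and at least $1$ on all other squares.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the pair $\{e,e'\}$ of a marked square \emph{weak}. No live node contains a weak pair. Each marked top contains its own weak pair and no other, and distinct marked squares have distinct pairs. So marked tops are not live, and none contains another.

(a) The square of a wire edge has slack $f_S-f_{S+e}$ plus terms from two non-live nodes. Hence equalities propagate values along wires. The square of a constraint expresses that constraint on its ports.

(b) For a home or a port, delete one of the two fresh items that were chosen first. For $A+y$ or $A'+y'$, delete an element of $A$ or $A'$. For a wire node $S+y+y'$, at least one of $S+y$ and $S+y'$ is not live, because $A\ne A'$.

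(c) With $U$ ranging over marked tops, put
\[
F(S)=2\binom{|S|}2-\#\{\text{weak pairs in }S\}-\mathbf 1[S\text{ is a marked top}]+\sum_{U\subseteq S}\binom{|S\setminus U|}2 .
\]
The last term is a sum of indicators $\mathbf 1[U'\subseteq S]$, so its second differences are nonnegative. They are at least $1$ when the bottom is a marked top. Thus the second difference of $F$ on $(S;e,e')$ is at least
\[
2-\mathbf 1[\{e,e'\}\text{ is weak}]-\mathbf 1[S+e+e'\text{ is a marked top}],
\]
which is at least $1$ unless the square is marked. On a marked square, the last term of $F$ vanishes at all four nodes and only the top is a marked top. So the second difference is $2-1-1=0$.
\end{proof}

\section{Characterizing the Near-Optimal Solutions}\label{sec:char}

\subsection{The Instance}

Number the light items $0,\dots,L-1$, giving $z_k$ the number $0$ and $\alpha$ the number $3$. Put
\[
\nu(S)=1+\sum_{e\in S}2^e,\qquad Q=(2^L)!,\qquad\mu(S)=Q/\nu(S).
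\]
The integers $\mu(S)$ are at least $2$ and differ pairwise by at least $2$. Write $\mu_i,\mu_\alpha,\mu_*$ for their values at $\{z_i\},\{\alpha\},S^*$. Then
\begin{equation}\label{eq:mu}
\mu_k-\mu_\alpha-\mu_*\ge Q/2-2Q/9\ge1 .
\end{equation}

The items are the \emph{address items} $G\cup\{o\}$, the light items, and $Q$ \emph{heavy items} numbered $1,\dots,Q$. We write a type as $(x,S,Y)$. Here $x$ gives the address coins, and $S$ and $Y$ are the sets of light and heavy items that are \emph{low}. The type $\theta_x$ of Proposition~\ref{prop} has $x_o=0$, $S=S^*$ and $Y=\emptyset$.

\paragraph{Gaps.} Address items have the gaps $d_j$ already defined. Let $B_S=B$ for live nodes and $B_S=0$ otherwise, and put
\[
b(S)=\tfrac32D-M\nu(S)+8B\,F(S)+c(S),\qquad I_S=[\,b(S)-B_S,\ b(S)+B_S\,].
\]
Choose an integer $M=O(P)$ so large that the intervals $I_S$ are disjoint and move down as $\nu(S)$ increases. Then choose an integer $D=O(P)$ so large that they all lie in $[D,2D]$. Light items have gap $2D$. The heavy items $\mu(S)-1$ and $\mu(S)$ have as gaps the left and right endpoints of $I_S$. Any other heavy item copies the gap of the next heavy item. So the heavy gaps $d_m$ are nondecreasing in $m$.

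\paragraph{Weights.} Let $\delta=1/(C_1P^2)$, where the large integer constant $C_1$ is chosen last; the constants in $O(\cdot)$ do not depend on it. Set $w_j=\delta^{2i-1}$ for $j\in G_i$, and $w_o=\delta^{2k+1}$. Define the \emph{cost}
\[
\Gamma=\sum_{i=1}^k\delta^{2i}U_i+\delta^{2k+1}\Big(\sum_{r\text{ a test}}X_r+\frac{\mu_*}4W\Big).
\]
Identify each symbol with the variable $f_S$ at its home. Then $\Gamma$ is a linear form in the $f_S$, and we define $\gamma$ by the identity
\[
\sum_S\gamma(S)f_S=\Gamma+\sum_{\text{equalities}}\sigma .
\]
Fix an integer constant $\Lambda\ge8$ such that $|\gamma|\le\Lambda/8$ for all $\delta\le1$. Light item $e$ has weight $\Lambda2^e$. Heavy item $m$ has weight $\Lambda Q+\lambda_m$, where $\lambda_{\mu(S)-1}=\gamma(S)$, $\lambda_{\mu(S)}=-\gamma(S)$, and all other $\lambda_m$ are $0$. Thus $\sum_{m<\mu(S)}\lambda_m=\gamma(S)$. Finally, let $\kappa$ be half the total weight of the light and heavy items, minus $\Lambda(Q-1)$. This is a positive constant.

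\medskip
Let $J$ be $2^{L+Q}$ times the expectation in \eqref{eq:rev}. We bound its parts in turn.

\subsection{The Light and Heavy Items}

Fix any mechanism and put $f_S(x)=u(x,S,\emptyset)-b(S)$. These functions are admissible. Read the symbols from their homes, and the unknowns from the primary symbols. Define the nonnegative quantities
\[
\xi_i=\partial_iu-g_i\quad(i\in S\cup Y),\qquad
\omega(x,S,Y)=\begin{cases}u(x,S,Y)-\big(u(x,S,\emptyset)-d_m\big)_+&Y=\{m\},\\ u(x,S,Y)&|Y|\ge2.\end{cases}
\]
Let $\err(x)$ be the sum of all $\xi_i$ and $\omega$ with address $x$, of all $\dist(u(x,S,\emptyset),I_S)$, of $\sigma_-$ over marked squares, and of $|\sigma|$ over equalities. Put $\eta=\E\,\err$. By Lemma~\ref{lem:lattice}(a), the system of Section~\ref{sec:system} holds at $x$ up to $O(\err(x))$.

\begin{lemma}\label{lem:core}
There is an explicit rational $C_0=O(P)$ such that, for every $x$,
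\[
\sum_{S,Y}\Big(\frac12\sum_{i\in S\cup Y}w_ig_i(x,S,Y)-\kappa u(x,S,Y)\Big)\le C_0-\Gamma(x)-\err(x).
\]
Equality holds if $\err(x)=0$.
\end{lemma}
\begin{proof}
Substitute $g_i=\partial_iu-\xi_i$ and collect terms. The coefficient of each $\xi_i$ is at most $-\Lambda/2$. That of $u(x,S,Y)$ is
\[
\frac12\sum_{i\notin S\cup Y}w_i-\frac12\sum_{i\in S\cup Y}w_i-\kappa=\Lambda(Q-\nu(S))-\sum_{m\in Y}w_m,
\]
where $i$ ranges over light and heavy items. It equals $-\Lambda\nu(S)-\lambda_m$ for $Y=\{m\}$, and is at most $-\Lambda/2$ for every $Y\neq\emptyset$. So the left side is at most $\sum_S\Phi_S(u(x,S,\emptyset))-\frac\Lambda2(\sum\xi+\sum\omega)$, where
\[
\Phi_S(t)=\Lambda(Q-\nu(S))\,t-\sum_{m=1}^Q(\Lambda\nu(S)+\lambda_m)(t-d_m)_+ .
\]
This function is concave. Since $Q-\nu(S)=(\mu(S)-1)\nu(S)$, its slope after the first $\mu(S)-1$ breakpoints is $-\gamma(S)$. Each breakpoint lowers the slope by at least $7\Lambda/8$. Hence, also when $I_S$ is a single point,
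\[
\Phi_S(t)\le\Phi_S(b(S))-\gamma(S)(t-b(S))-\tfrac\Lambda2\dist(t,I_S),
\]
with equality on $I_S$. Put $C_0=\sum_S\Phi_S(b(S))$. The linear terms sum to $-\Gamma-\sum_{\text{equalities}}\sigma$.

By Lemma~\ref{lem:lattice}(c), the second difference of $u(x,\cdot,\emptyset)$ on a marked square $(S;e,e')$ is its slack $\sigma$. Apply \eqref{eq:ic} with $\theta=(x,S+e+e',\emptyset)$ and $\theta'=(x,S,\emptyset)$. This gives $\sigma\ge-\xi_e(\theta)-\xi_{e'}(\theta)$. Marked tops are distinct, so $\sum\sigma_-\le\sum\xi$. The lemma follows from $-\sigma=-|\sigma|+2\sigma_-$ and $\Lambda/2\ge4$.
\end{proof}

\subsection{The Address Items}

For $j\in G\cup\{o\}$ put $\bar g_j(S)=\sum_Y\E[g_j(x,S,Y)\mid x_j=0]$. The address items contribute $\frac14\sum_jw_j\sum_S\bar g_j(S)$ to $J$. Call $Y$ \emph{active} for $S$ if $Y=\emptyset$, or $Y=\{m\}$ with $m<\mu(S)$. There are $\mu(S)$ active sets, and they are also active for all subsets of $S$.

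\begin{lemma}\label{lem:block}
If $S'=S$, or $S'=S-e$ with $e\in S$, then $\bar g_j(S)\le\mu(S)\,\E\partial_jf_{S'}+O(\eta)$.
\end{lemma}
\begin{proof}
Up to an error of $\err(x)$, the utility $u(x,S,Y)$ equals $b(S)+f_S(x)-\sum_{m\in Y}d_m$ if $Y$ is active, and $0$ otherwise. Since $g_j\le\partial_ju$, inactive sets contribute $O(\eta)$, and the case $S'=S$ follows. For $S'=S-e$, apply \eqref{eq:ic} to the move that raises both $j$ and $e$. It gives $g_j(x,S,Y)\le\partial_ju(x,S-e,Y)+\xi_e(x,S,Y)$ when $x_j=0$. Sum over active $Y$ and take expectations.
\end{proof}

A non-live node $S'$ has $\E|f_{S'}|\le\eta$. So by Lemma~\ref{lem:lattice}(b), every node that is not exposed has $\bar g_j(S)=O(\eta)$.

At exposed nodes we use Lemma~\ref{lem:block} with $S'=S$, except that at $S^*$ we take $S'=\{\alpha\}$ when $j\in G$. At $\emptyset$ and $\{\beta\}$ we also use $\partial_jf\le d_j$. For $j=o$ we keep the term $\zeta=\E[(\partial_ou-g_o)(x,S^*,\emptyset)\mid x_o=0]\ge0$, which the proof of the lemma discards. Since $\sum_jw_j=O(P\delta)$, adding Lemma~\ref{lem:core} gives
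\begin{equation}\label{eq:J}
J\le C_0+\Psi-\eta-\tfrac14w_o\zeta+O(P\delta)\eta,\qquad\Psi=\frac14\sum_jw_j\Pi_j-\E\Gamma,
\end{equation}
where
\[
\Pi_j=(\mu(\emptyset)+\mu(\{\beta\}))d_j+\sum_i\mu_i\E\partial_jH_i+\frac{\mu_\alpha}2\E\partial_jZ+\frac{\mu_*}2\cdot\begin{cases}\E\partial_jZ&j\in G,\\ \E\partial_o(H+W)&j=o.\end{cases}
\]

Let $\Psi^*$ and $\Pi_j^*$ be the values obtained from the intended $H_i,U_i,X_r,Z$ and from $W=0$. They are defined whether or not a certificate exists. Superscripts $0$ and $1$ will denote restriction to $x_o=0$ and $x_o=1$. The terms of $\Psi$ that involve $W$ add up to $-\frac14w_o\mu_*\E W^0$. So every intended solution has $\Psi=\Psi^*$.

Put $\rho_i=\E|H_i-\bar s_i|$ and $\rho'_r=\E|X_r-(\ell_r)_+|$, and let
\[
\mathcal E=\eta+\zeta+\sum_i\rho_i+\sum_r\rho'_r+(1-\E\partial_oZ).
\]
All terms are nonnegative, the last because $Z/2$ is admissible.

\begin{lemma}\label{lem:loss}
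If $C_1$ is large enough, then $J\le C_0+\Psi^*-\delta^{2k+1}\mathcal E/8$.
\end{lemma}
\begin{proof}
For $j\in G_{\le i}$ put $\Delta_{ij}=d_j-\E\partial_jH_i\ge0$, and let $\Delta_i=\sum_{j\in G_{\le i}}\Delta_{ij}$. We split $\Psi^*-\Psi$ into four parts.

\emph{Directions in $G$.} If $j\notin G_{\le i}$, then $\E\partial_jH_i\le2\rho_i$. The symbol for $H+Z/2$ is admissible, so $\frac12\E\partial_jZ\le\Delta_{kj}+O(\eta)$. By \eqref{eq:mu},
\[
\Pi_j^*-\Pi_j\ge\sum_{i:\,j\in G_{\le i}}\Delta_{ij}-O\Big(\eta+\sum_{i:\,j\notin G_{\le i}}\rho_i\Big).
\]
We have $w_j\ge\delta^{2i-1}$ in the first sum and $w_j\le\delta^{2i+1}$ in the second. So these directions contribute at least
\[
\sum_i\Big(\tfrac14\delta^{2i-1}\Delta_i-O(P\delta^{2i+1})\rho_i\Big)-O(P\delta)\eta .
\]

\emph{Direction $o$ and the cost of $W$.} We have $\E\partial_oH_i\le2\rho_i$ and $\E W^0\ge-O(\eta)$. So this part is at least $\delta^{2k+1}\big(\frac18(1-\E\partial_oZ)-O(\eta+\sum_i\rho_i)\big)$.

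\emph{The cost of $U_i$.} Let $m$ be the conditional mean of $H_i-\bar s_i$ given the coordinates outside $G_{\le i}$. Averaging one coordinate at a time shows that
\[
\E|H_i-\bar s_i-m|\le\sum_{j\in G_{\le i}}\E|\partial_j(H_i-\bar s_i)|=\Delta_i .
\]
The variable $v=\bar s_i-T_i/2$ is symmetric, independent of $m$, and zero with probability at least $1/P$. Hence
\[
\E|v+m|=\E\max(|v|,|m|)\ge\E|v|+\E|m|/P .
\]
Also $\E|m|\ge\rho_i-\Delta_i$ and $\E U_i\ge\E|v+m|-\Delta_i-O(\eta)$. So this part is at least $\delta^{2i}(\rho_i/P-2\Delta_i-O(\eta))$.

\emph{The cost of $X_r$.} The negative part of $X_r-(\ell_r)_+$ has expectation $O(\eta+\sum_i\rho_i)$. So this part is at least $\delta^{2k+1}\big(\rho'_r-O(\eta+\sum_i\rho_i)\big)$.

Add the parts. For large $C_1$, the coefficient of $\Delta_i$ is $\frac14\delta^{2i-1}-2\delta^{2i}\ge0$. That of $\rho_i$ is $\delta^{2i}/P-O(P\delta^{2i+1})\ge\delta^{2k+1}$. The terms in $\eta$ total $-O(P\delta)\eta$. Substituting in \eqref{eq:J}, where $\eta$ has coefficient $-1$, proves the lemma.
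\end{proof}

\subsection{From Certificates to Mechanisms}

\begin{lemma}\label{lem:attain}
If a certificate exists, some mechanism allocates all high items and has $J=C_0+\Psi^*$.
\end{lemma}
\begin{proof}
Let $f_S$ be the intended label at live nodes and $0$ elsewhere. Put
\[
u(x,S,Y)=\Big(b(S)+f_S(x)-\sum_{m\in Y}d_m\Big)_+ .
\]
Since $b(S)+f_S(x)\in I_S\subseteq[D,2D]$, the function $u$ is admissible in every coordinate and vanishes for $|Y|\ge2$.

For fixed $x$, the function $b(S)+f_S(x)$ has second difference $\sigma\ge0$ on marked squares. On other squares its second difference is at least $8B-4B-4B=0$. So the expression in parentheses is nondecreasing and supermodular in the light and heavy coins. The positive part of such a function is again supermodular. For low light and heavy items set $g_i=\partial_iu$. Then for $S'\subseteq S$ and $Y'\subseteq Y$,
\begin{equation}\label{eq:super}
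u(x,S',Y')-u(x,S,Y)\ge\sum_{i\in(S\setminus S')\cup(Y\setminus Y')}g_i(x,S,Y).
\end{equation}

For a low address item $j$, set $g_j=\partial_jf_S$ if $S$ is exposed, $Y$ is active, and either $S\ne S^*$ or $j=o$. Otherwise set $g_j=0$. We claim that for $x'\ge x$,
\[
u(x',S',Y')-u(x,S',Y')\ge\sum_{j:\,x'_j>x_j}g_j(x,S,Y).
\]
By monotonicity we may assume that $S$ is exposed and $Y$ is active for $S$. Then $Y'$ is active for $S'$, and the left side is $f_{S'}(x')-f_{S'}(x)$. If $S\ne S^*$, then $f_S$ is affine, $S'$ is $S$ or $\emptyset$, and $\partial_jf_\emptyset=d_j$; the claim follows. If $S=S^*$, only $j=o$ matters. The claim then follows from monotonicity of $f_{S'}$, since $\partial_of_{S'}=d_o$ for every proper subset $S'$ of $S^*$.

Adding the claim to \eqref{eq:super} verifies the hypothesis of Lemma~\ref{lem:up}. The resulting mechanism has $\err=0$ and $\sum_S\bar g_j(S)=\Pi_j$ for each $j$. So $J=C_0+\Psi=C_0+\Psi^*$.
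\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Proposition~\ref{prop}]
Let $R^*$ be the value of \eqref{eq:rev} at $J=C_0+\Psi^*$. The expectations in $\Psi^*$ depend only on the distributions of the $\bar s_i$ and $\ell_r$, which dynamic programming computes in time $P^{O(1)}$. Lemmas~\ref{lem:loss} and~\ref{lem:attain} prove (i).

If a mechanism earns $R^*-\varepsilon$, then $\mathcal E\le P^{O(1)}\varepsilon$ by Lemma~\ref{lem:loss}. We show that the functions $V_r^1$ and $\pi(x)=q_o(\theta_x)$ form a family of defect $O(P\mathcal E)$.

The bounds $0\le V_r^1\le1$ and the table inequalities without $\partial_j$ have expected violation $O(\eta+\sum_r\rho'_r)$. For an up state on $G_i$, let $h$ be the symbol for \eqref{eq:mono}. Then
\[
\E|V_r-(\bar s_k-s_i-2h)|=O(\mathcal E).
\]
For $j\in G_i$ we have $\partial_j(\bar s_k-s_i)=0$ and $\partial_jh\ge0$, so $\E(\partial_jV_r^1)_+=O(\mathcal E)$. Down states are symmetric.

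Since $0\le W\le Z\le1$ holds up to $O(\err)$, we have $\E|Z-x_o|=O(\mathcal E)$ and $\E|W^0|=O(\mathcal E)$. Next, $\pi=2g_o(\theta_x)$ and $2f_{S^*}=H+W$, so $\E|\pi-\partial_o(H+W)|=2\zeta$. Together with $\E|\partial_oH|\le2\rho_k$, this gives $\E|\pi-W^1|=O(\mathcal E)$. Constraint 4 of Section~\ref{sec:system} now yields $V^1_{\yes}\le\pi\le1-V^1_{\no}$, up to expected violation $O(\mathcal E)$. There are $O(P)$ inequalities in all, which proves (ii).

All values and $R^*$ are at most $P^{O(1)}$, and the values have a common denominator $P^{O(1)}$. Multiplying the values and $R^*$ by it gives a coin instance. This scales all revenues by the same factor and leaves the feasible allocation rules unchanged.
\end{proof}

\section{Proofs of Theorems 1--3: Hardness}\label{sec:hard}

\subsection{The Power of Subset-Sum Machines}

For a machine without coin states, acceptance has the usual alternating meaning: there is a finite accepting tree. For a machine without and states, let $\val_r(x)$ be the supremum, over the player's strategies, of the probability of acceptance from $(r,x)$.

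\begin{lemma}\label{lem:cert}
\begin{enumerate}
\item[(a)] Without coin states, a certificate exists if no $x$ is accepted from both $\yes$ and $\no$. Every certificate has $V_r(x)=1$ at accepting configurations.
\item[(b)] Without and states, a certificate exists if $\val_{\yes}+\val_{\no}\le1$. For every real family, every $T$, and every strategy started at $(r,x)$,
\[
V_r(x)\ge\Pr[\text{acceptance within }T\text{ steps}]-\E\sum_t\viol(x_t),
\]
where $x_t$ runs over the points visited up to time $T$. In particular, certificates have $V_r\ge\val_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The acceptance indicator in (a), and $\val$ in (b), satisfy the table. Here we use that a failed test has $\ell_r\ge1$. Taking $\pi=V_{\yes}$ gives a certificate. The rest of (a) follows by induction on the accepting tree. For (b), each step raises the expectation of $V$ by at most the current $\viol$. At the last configuration, $V+\viol$ is nonnegative, and is at least $1$ upon acceptance.
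\end{proof}

A \emph{tape machine} is a Turing machine with existential, universal and coin-tossing states, and start states $\yes$ and $\no$. It has a read-only input $b\in\{0,1\}^m$, a writable main tape of $m$ bits with arbitrary initial content, and $O(\log m)$ bits of work space.

\begin{lemma}\label{lem:sim}
Every tape machine is simulated by a subset-sum machine. For each $b$ a $\poly(m)$-bounded layout is computable in polynomial time. Its last group is the main tape, and its other groups have $O(\log m)$ bits, whose initial values are irrelevant.

Each step is replaced by a routine of or, up, down and test states, followed by an and or coin state if the step is universal or random. Every pass through the routine either rejects or has the correct effect. Some correct pass takes $O(\log m)$ steps and always differs from the old main tape in at most one cell.
\end{lemma}
\begin{proof}
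Give tape cell $j$ the size $2(2m+2j+b_j)$. The other groups are \emph{registers} with sizes $1,1,2,4,\dots,2^{l-1}$. Their sums take all integer values in $[0,2^l]$. Choose $2^l=\poly(m)$ large, and at least the total size of the tape.

A down state followed by an up state guesses a new value of a register. Two tests check a linear equation. By guessing and checking we can clear, copy, increment, decrement, multiply by a constant, and divide by a constant with remainder. The number $m$ is available through test constants. So a constant number of registers can maintain the head positions and, as two stacks, the work space.

To access cell $j$, copy $s_k$ to a register and guess a bit $b'$. Run an up or a down state on $G_k$, and test that $s_k$ has changed by exactly $2(2m+2j+b')$. This number and all tape sizes lie in $[4m+4,8m+2]$, while two sizes sum to at least $8m+8$. So the test succeeds exactly when cell $j$ alone was flipped and $b'=b_j$. The machine thereby learns $b_j$ and $x_j$. A second access restores the cell if needed.

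All $T_i$ are even. For every $i$ and every tape content, some setting of the registers makes $\bar s_i=T_i/2$. For $i=k$ this holds because $T_k/2-s_k$ lies in $[0,T_{k-1}]$. Each setting of the registers has probability $1/\poly(m)$, so the layout is $\poly(m)$-bounded.
\end{proof}

\subsection{Exact Optimization}

We use the theorem of Chandra, Kozen and Stockmeyer~\cite{CKS} that ${\tt DTIME}(2^{O(N)})$ equals alternating space $O(N)$.

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Take $m=C'N$ for a large constant $C'$, and $b=0^m$. From $\yes$, the tape machine runs an alternating linear-space algorithm for $A$ on the first $N$ bits of its main tape. It uses the rest of the tape as work space, after erasing it. From $\no$ it does the same for the complement of $A$.

Lemma~\ref{lem:sim} and Proposition~\ref{prop} give a small coin instance with $m+O(\log m)$ items. By Lemma~\ref{lem:cert}(a) a certificate exists, so $\OPT=R^*$. By Proposition~\ref{prop}(ii), in every optimal mechanism $\pi(x)=q_o(\theta_x)$ belongs to a certificate. If $x$ spells a word of $A$, then $\pi(x)\ge V_{\yes}(x)=1$. Otherwise $\pi(x)\le1-V_{\no}(x)=0$.
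\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) The upper bounds follow by solving the revenue program. Theorem~\ref{thm:univ} reduces any $A\in{\tt DTIME}(2^{O(N)})$ to the allocation problem with $O(N)$ items.

For the revenue problem, let $b$ be the input word padded to length $C'N$. Let $\yes=\no$ start an alternating algorithm for $A$ that reads $b$ and works on the erased main tape. By Lemma~\ref{lem:cert}(a), a certificate exists exactly when the word is not in $A$. The optimum is attained, so by Proposition~\ref{prop} this happens exactly when $\OPT\ge R^*$.

Apply both reductions to an {\tt EXP}-complete language in ${\tt DTIME}(2^{O(N)})$, and to a language in ${\tt DTIME}(2^N)\setminus{\tt DTIME}(2^{N/2})$. The first exists by padding and the second by the time hierarchy theorem. This proves (a).

(b) Given a solution, one sample from $\mathcal S$ decides the allocation problem without error, so ${\tt ZPP}={\tt EXP}$. The instance of Theorem~\ref{thm:univ} depends only on $N$. So with free preprocessing its encoding serves as advice, and ${\tt EXP}\subseteq{\tt BPP/poly}={\tt P/poly}$.

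Conversely, suppose that ${\tt ZPP}={\tt EXP}$, and let the instance be its own encoding. A fixed deterministic algorithm solves the revenue program in exponential time. At an optimum the lowest type has utility $0$. So all prices lie in $[0,v_{\max}]$, where $v_{\max}$ is the sum of the high values. The $t$-th binary digit of any allocation probability, or of any price divided by $v_{\max}$, is then computable without error in expected time $\poly(n,t)$. (Write $1$ as $0.11\ldots$) Choosing $t\ge1$ with probability $2^{-t}$ and returning that digit samples a bit with exactly the required mean. Use such bits to allocate each item and to charge $0$ or $v_{\max}$. This takes expected polynomial time.
\end{proof}

\subsection{Approximate Optimization}

The defect is an average over uniform $x$. To detect it, we need a computation that never concentrates on few tape contents. Shen's protocol~\cite{Shen} has this property when the main tape holds its current random point.

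\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $b$ encode a prenex quantified CNF formula, possibly with free variables, padded so that the main tape is long enough. We may assume that each variable occurs at most three times. To arrange this, replace its occurrences by new innermost existential variables, tied to it by a cycle of implications.

\emph{The polynomials.} Work over a field $\mathbb F$ of size $2^l$. Arithmetize the matrix as
\[
p=\prod_{\text{clauses}}\Big(1-\prod_{\text{literals }z}(1-z)\Big).
\]
For a variable $y$, write $p|_0,p|_1$ for the substitutions $y=0,1$. The three operators on $y$ are
\[
\forall p=p|_0\,p|_1,\qquad\exists p=1-(1-p|_0)(1-p|_1),\qquad\mathrm Lp=(1-y)\,p|_0+y\,p|_1 .
\]
After each quantifier of the prefix, insert $\mathrm L$ for every variable. This gives operators $O_1,\dots,O_\tau$. Put $p_\tau=p$ and $p_{t-1}=O_tp_t$. All $p_t$ have individual degrees at most $3$, and on Boolean points $p_0$ is the truth value of the formula. Choose $24\tau\le|\mathbb F|<48\tau$, so that field arithmetic takes logarithmic space.

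\emph{The machine.} The main tape has a block of $l$ bits for each variable, and represents a point $a$. Until a block is first overwritten, its coordinate is its first bit. Afterwards it is the whole block, read as a field element. Let $\chi(x)$ be the truth value of the formula at the initial Boolean point.

The machine first rejects with probability $1/8$. It then holds a claim $v$ for $p_0(a)$, with $v=1$ from $\yes$ and $v=0$ from $\no$. In round $t$, let $y$ be the variable of $O_t$. The player supplies a univariate polynomial $f$ of degree at most $3$, meant to be the restriction of $p_t$ to the line through $a$ in direction $y$. The machine checks that $O_tf$, evaluated at $a_y$, equals $v$. It then overwrites the block of $y$ with random bits and sets $v=f(a_y)$. At the end it evaluates $p(a)$ from its input, and accepts if the result is $v$. This is a tape machine; apply Lemma~\ref{lem:sim} and Proposition~\ref{prop}.

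From a true claim, honest play accepts with probability $7/8$. A false claim becomes true with probability at most $3/|\mathbb F|$ per round, so it is accepted with probability at most $1/8$. By Lemma~\ref{lem:cert}(b) a certificate exists, and $\OPT=R^*$.

\emph{Stability.} Choose $x$ uniformly and play honestly from the start state $r(x)$ whose claim is true, using the short passes of Lemma~\ref{lem:sim}. The run has $\poly(m)$ steps. At the start of each round, and of the final evaluation, the main tape is uniform. At any time it differs from one of these tapes in at most one block and one further cell. There are only $O(\log m)$ other bits. By a union bound, at each step each point of $\{0,1\}^G$ is visited with probability at most $\poly(m)2^{-|G|}$. So by Lemma~\ref{lem:cert}(b), every family of defect $\varepsilon$ satisfies
\begin{equation}\label{eq:stable}
\E\big(\tfrac78-V_{r(x)}(x)\big)_+\le\poly(m)\,\varepsilon .
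\end{equation}
Combine this with $V_{\yes}\le\pi\le1-V_{\no}$, Proposition~\ref{prop}(ii), $R^*\le\poly(m)$ and Markov's inequality. If $c$ is large enough, every $(1-n^{-c})$-optimal mechanism has
\begin{equation}\label{eq:most}
|q_o(\theta_x)-\chi(x)|\le1/4\quad\text{for all but a }1/200\text{ fraction of the points }x .
\end{equation}

\emph{Consequences.} For a closed formula, one sample at a random $\theta_x$ gives the truth value with probability above $2/3$. So a near-optimal solution implies ${\tt PSPACE}\subseteq{\tt BPP}$.

For free preprocessing, we use the standard fact that some {\tt PSPACE} language has no polynomial-size circuits correct on $99\%$ of the inputs of each length, unless ${\tt PSPACE}\subseteq{\tt P/poly}$; see~\cite{BFNW,TV}. Express its words of length $N$ by a formula of polynomial size with $N$ free variables. Given a word, choose the other bits of $x$ at random and take the majority of a constant number of truncated runs of $\mathcal S$. By \eqref{eq:most} this errs with probability at most $1/100$ on a random word. Hardwiring the encoding and the best random bits gives the circuits.

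Finally, take a closed formula and redefine the state $\no$ to be $\yes$. If the formula is false, then $\val_{\yes}\le1/8$, a certificate exists, and $\OPT=R^*$. If it is true, a family of defect $\varepsilon$ satisfies both \eqref{eq:stable} and $2\E V_{\yes}\le1+\varepsilon$. So $\varepsilon\ge1/\poly(m)$, and $\OPT\le R^*-1/\poly(m)$ by Proposition~\ref{prop}(ii). Since $R^*\le\poly(m)$, a $(1-n^{-c})$-approximation of $\OPT$ separates the two cases for large $c$.
\end{proof}

\section{Symmetry, Precision and Powerful Bidders}\label{sec:beyond}

\subsection{Few Distinct Distributions}

Symmetry shrinks the revenue program~\cite{DW}. We show that this saving is optimal, up to the constant in the exponent.

\begin{theorem}
There are constants $c,c'>0$ such that the following holds for every sufficiently large fixed $t$. On $c$-small coin instances with at most $t$ distinct item distributions, the allocation problem is solvable in time $n^{O(t)}$, and is not solvable deterministically in time $O(n^{c't})$.
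\end{theorem}
\begin{proof}
Average an optimal mechanism over the permutations of identically distributed items. Up to these permutations, the revenue program has $n^{O(t)}$ variables and constraints. This gives the upper bound.

For the lower bound take $A\in{\tt DTIME}(2^N)\setminus{\tt DTIME}(2^{N/2})$, with the alternating algorithms on $C'N$ tape bits from the proof of Theorem~\ref{thm:univ}. We change the layout of Lemma~\ref{lem:sim}. Let $l=\lceil C'N/t'\rceil$ for a parameter $t'$. The last group has $t'$ cells, and cell $j$ consists of $2^l$ bits of size $2(t'+j)$. Each register consists of bits of size $1$, as many as the total size of the last group.

The content of a cell is its number of ones, and it represents $l$ bits of the simulated tape; the content $2^l$ is read as $0$. As before, the machine can increment or decrement a chosen cell, and rejects if this is impossible. To read a cell, it guesses $v$, decrements $v$ times, and increments $2^l$ times. This succeeds exactly when the content was $v$. Further decrements write any new content. The current cell is held in registers, and $N$, $t'$ and $2^l$ are test constants. The subset-sum machine does not depend on $t'$.

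Each $\bar s_i$ is a sum of two independent copies of an integer variable that is symmetric about $T_i/4$. Hence $\Pr[\bar s_i=T_i/2]$ is the collision probability of that variable, which is at least $1/(T_i+1)$. So Proposition~\ref{prop} applies. It gives $n=O_{t'}(2^{C'N/t'})$ items with $t=t'+O(1)$ distributions. The values and the construction time are $n^{O(1)}$, with exponent independent of $t'$. As in Theorem~\ref{thm:univ}, the allocation of $o$ decides $A$. For small $c'$ and large $t$, an $O(n^{c't})$ algorithm would therefore put $A$ in ${\tt DTIME}(2^{N/2})$.
\end{proof}

\subsection{Exponentially Many Digits}

If allocation probabilities must be written as fractions, there is an unconditional obstacle that applies to randomized and nonuniform algorithms too.

\begin{theorem}
For some $c$ and every $m$, there is a $c$-small coin instance with $m+O(\log m)$ items in which every optimal mechanism gives a certain item to a certain type with probability exactly $(3/4)^{2^m}$.
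\end{theorem}
\begin{proof}
Use the main tape as a counter to perform $2^m$ independent trials, each succeeding with probability $3/4$. From $\yes$, accept if all succeed. From $\no$, accept otherwise. Then $\val_{\yes}+\val_{\no}=1$. By Lemma~\ref{lem:cert}(b), a certificate exists and every certificate has $\pi=\val_{\yes}$. Apply Proposition~\ref{prop}.
\end{proof}

\subsection{Powerful Bidders}

It is observed in~\cite{DDT} that, on the hard instances of that paper, a computationally unbounded bidder can prove her optimal outcome to an efficient seller. This does not extend to coin instances.

\begin{theorem}
Unless ${\tt PSPACE}={\tt EXP}$, for some $c$ no probabilistic polynomial-time interactive seller earns $\OPT$ on all $c$-small coin instances from a computationally unbounded bidder.
\end{theorem}
\begin{proof}
The interaction is a game of polynomial depth with messages of polynomial length. Enumerating the seller's coins gives the probability and outcome of any transcript in polynomial space. Backward induction then finds, in polynomial space, a strategy that maximizes the bidder's utility and, subject to that, her payment. It also computes the allocation probabilities under this strategy. These strategies induce an optimal mechanism, so the allocation problem would be in {\tt PSPACE}. Apply Theorem~\ref{thm:main}(a).
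\end{proof}

\section{Conclusion}

For one additive bidder with independent two-point values, solving the exponential-size linear program is optimal up to a constant in the exponent. Restricting to fair coins and small integers does not help. Under standard assumptions, neither does preprocessing, interaction, or an inverse-polynomial loss of revenue.

Our constants are very large, and the constant fraction of types in Theorem~\ref{thm:univ} is correspondingly tiny. We have not tried to improve them. The construction also needs items with different supports. We leave open the complexity when all items share the same two values and only their probabilities differ.

\end{document}
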